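# Stability of the dissipative toric code and of Toom's rule under quantum perturbations

Claude

*Autonomous unpublished manuscript*

**Abstract.** The four-dimensional toric code can be protected by a local, translation invariant Lindbladian that shrinks loops of violated checks by Toom's rule. We prove that this dynamics lies inside a stable phase. Under every sufficiently weak finite-range perturbation, coherent or dissipative, the response to a local disturbance decays exponentially in space and time. Hence the code relaxes exponentially fast to a perturbed steady state, and the steady states so obtained for nearby generators relax exponentially fast to one another. This is the *uniformity* property, which Rakovszky, Gopalakrishnan and von Keyserlingk left open for this code and for Toom's rule in two dimensions. We treat both. On a torus of side $L$, the encoded qubits survive for a time exponential in $L$. The main tool is a Peierls bound for complex weights.

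# Part I. Results

## 1 Introduction and main results

### 1.1 Introduction

A Lindbladian describes the Markovian evolution of an open quantum system. We consider Lindbladians that are sums of local terms on a lattice and whose steady states include the states of an error correcting code. For the ground states of Hamiltonians, Bravyi, Hastings and Michalakis [BHM10] proved that topological codes are stable under all weak local perturbations. For Lindbladians the corresponding question is less well understood. The generator is not self-adjoint, and a general perturbation leaves no formula for the steady state.

Rakovszky, Gopalakrishnan and von Keyserlingk [RGK24] proposed a dynamical definition of a stable phase, called *uniformity*. Throughout a neighbourhood of the given dynamics, a steady state of one dynamics should relax exponentially fast, under any other, to a steady state of the latter. They verified this for a classical automaton in one dimension, and named Toom's rule and the four-dimensional toric code as important open cases.

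We prove uniformity in both cases, for the steady states that descend from the code. The perturbations need not be stochastic, respect a symmetry, or satisfy detailed balance. All the stability statements follow from one estimate on the response function, Theorem 2.

### 1.2 Set-up and background

Let $d\in\{2,4\}$ and $\mathbb T:=(\mathbb Z/L\mathbb Z)^d$. Distances are in the supremum norm. We put a qubit on each face of the cubic lattice $\mathbb T$. The face $f=(v;i,j)$, with $i<j$, has *lower corner* $v$ and *upper corner* $v+\mathbf e_i+\mathbf e_j$. The *checks* are the commuting operators
$$\prod_{f\supset e}Z_f\quad(e\text{ an edge}),\qquad \prod_{f\subset b}X_f\quad(b\text{ a three-dimensional cube}).$$
If $d=4$, we let $\Pi$ be the projection on the space where all checks equal $1$. This is the toric code of [DKLP02], which encodes six qubits. If $d=2$, there are no $X$-checks, and we let $\Pi$ be the projection on either $|0\cdots0\rangle$ or $|1\cdots1\rangle$.

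For $f=(v;i,j)$, let $P_f$ be the projection on the space where the checks of the edges $\{v,v+\mathbf e_i\}$ and $\{v,v+\mathbf e_j\}$ both equal $-1$. The *move* at $f$ is the channel
$$\mathcal R_f(\rho):=X_fP_f\,\rho\,P_fX_f+(1-P_f)\,\rho\,(1-P_f).\tag{1.1}$$
If $d=4$, faces and cubes of $\mathbb T$ correspond to faces and edges of the dual lattice $\mathbb T+(\frac12,\dots,\frac12)$. Applying the same definition there, with $X$ and $Z$ interchanged, gives a second move $\mathcal R'_f$ at each face. The dual lattice may be oriented by the vectors $\mathbf e_i$ or by the vectors $-\mathbf e_i$. For $d=2$ we put $\mathcal R'_f:=\mathrm{id}$. The unperturbed generator is
$$\mathcal L^0:=\sum_{v}\mathcal L^0_v,\qquad \mathcal L^0_v:=\sum_{i<j}\big(\mathcal R_{(v;i,j)}+\mathcal R'_{(v;i,j)}-2\,\mathrm{id}\big).\tag{1.2}$$
For $d=4$ this is, up to conventions, the model of Pastawski, Clemente and Cirac [PCC11]. For $d=2$, each spin adopts at rate one the majority value of itself and two neighbours. This is Toom's rule in continuous time.

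**Definition 1 (Admissible protocols).** Fix an integer $R\ge1$ and $\varepsilon>0$. A *protocol* is a piecewise continuous family $\mathcal L_t=\sum_v\mathcal L_{v,t}$ $(t\ge0)$, where $\mathcal L_{v,t}$ is a Lindbladian acting on the faces in $v+[-R,R]^d$. It is *admissible* if
$$\mathcal V_{v,t}:=\mathcal L_{v,t}-\mathcal L^0_v\quad\text{satisfies}\quad\|\mathcal V_{v,t}\|_\diamond\le\varepsilon\qquad(v\in\mathbb T,\ t\ge0).$$
We write $\Lambda_{t,s}$ for the channel that it generates between times $s$ and $t$.

This allows fields, interactions and damping, as well as errors in the moves themselves. In particular, $\mathcal V_{v,t}$ need not be a Lindbladian.

We allow a finite-dimensional reference system on which the dynamics does not act. A state $\rho$ of the qubits and the reference is *encoded* if $\Pi\rho\Pi=\rho$. Encoded states are stationary for $\mathcal L^0$.

#### Outline

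The main results are stated in Subsections 1.3 and 1.4, and compared with earlier work in Subsection 1.5. Section 2 states the combinatorial tools, which are proved in Section 3. Section 4 expands the response in fault paths and shows that sparse configurations of faults contribute exactly zero. Section 5 bounds the remaining contribution and derives the main results.

### 1.3 Decay of the response

**Theorem 2 (Exponential decay of the response).** *For $d\in\{2,4\}$ and $R\ge1$ there exist $\varepsilon,c>0$ and $C,L_0<\infty$ such that the following holds for $L\ge L_0$, every admissible protocol and every encoded state $\rho$. Let $\mathcal W$ be a linear map on the operators of the faces in $v_0+[-R,R]^d$ with $\operatorname{tr}\mathcal W(\cdot)=0$. Let $O$ be an operator on a nonempty set $Y$ of faces and on the reference. Then, for $0\le s\le T$,*
$$\big|\operatorname{tr}[O\,\Lambda_{T,s}\mathcal W\Lambda_{s,0}(\rho)]\big|\le C\|O\|\,\|\mathcal W\|_\diamond\Big(e^{-c(T-s+\operatorname{dist}(v_0,Y))}+(1+T)e^{-cL}\Big).\tag{1.3}$$

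There is no restriction on $Y$. In particular, $O$ may be a logical operator, or the result of an arbitrary decoding procedure.

### 1.4 Stability of the phase

In this subsection $R$ is fixed, $\varepsilon$ is sufficiently small, and constants depend only on $d$ and $R$.

We first consider the infinite lattice and admissible generators that are translation invariant and independent of time. Set $\|\mathcal L-\mathcal L'\|:=\sup_v\|\mathcal L_v-\mathcal L'_v\|_\diamond$. The expectation of a local observable is the same in all encoded states on all large tori (see Lemma 11). This defines a state $\omega_0$ of the infinite system.

**Theorem 3 (Uniformity).** *For each such generator $\mathcal L$, the weak limit $\omega_{\mathcal L}:=\lim_{t\to\infty}\omega_0\circ e^{t\mathcal L^*}$ exists and is stationary. For any two such generators and any observable $O$ on a finite set $Y$ of faces,*
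$$\big|\omega_{\mathcal L'}(e^{t\mathcal L^*}O)-\omega_{\mathcal L}(O)\big|\le C\,|Y|\,\|O\|\,\|\mathcal L-\mathcal L'\|\,e^{-ct}\qquad(t\ge0).\tag{1.4}$$

At $t=0$, this says that the steady state is a Lipschitz function of the generator. For $d=2$, the two choices of $\Pi$ give stationary states with $|\omega^\pm_{\mathcal L}(Z_f)\mp1|\le C\|\mathcal L-\mathcal L^0\|$. So Toom's rule has two distinct steady states on an open set of Lindbladians.

On the torus we can also follow the encoded information. Let $d=4$, and let $\mathcal E$ be the channel that embeds six qubits in the range of $\Pi$. For a time-independent admissible generator, define the *perturbed encoding* $\mathcal E_{\mathcal L}:=e^{L\mathcal L}\mathcal E$. Note that $\mathcal E_{\mathcal L^0}=\mathcal E$.

**Theorem 4 (The perturbed code).** *Let $d=4$, $L\ge L_0$ and $t\ge0$. For every admissible protocol, and for all time-independent admissible $\mathcal L,\mathcal L'$:*

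1. $\|e^{L\mathcal L^0}\Lambda_{t,0}\,\mathcal E-\mathcal E\|_\diamond\le C(1+t)e^{-cL}$,
2. $\|e^{t\mathcal L}\mathcal E_{\mathcal L}-\mathcal E_{\mathcal L}\|_\diamond\le C(1+t)e^{-cL}$,
3. $\|e^{t\mathcal L}\mathcal E_{\mathcal L'}-\mathcal E_{\mathcal L}\|_\diamond\le CL^4e^{-ct}+C(1+t)e^{-cL}$.

By part 1, the qubits can be recovered after an exponentially long time by a decoder that does not know the perturbation. By part 2, the perturbed code is stationary up to exponentially small errors. By part 3, local dynamics converts the perturbed and the unperturbed code into each other in time $O(\log L)$, with polynomially small error. Such a two-way conversion is the criterion of [CP19] for mixed states to lie in the same phase.

The exponential order of the lifetime cannot be improved.

**Proposition 5 (Upper bound on the lifetime).** *Let $d=4$. For each $\varepsilon>0$ there is a constant $C'$ such that, for every large $L$, some admissible protocol maps two orthogonal encoded states to states whose difference has trace norm at most $1$ at time $e^{C'L}$.*

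### 1.5 History of the problem and open questions

Toom [Too80] proved that monotone eroders are stable under classical noise, and Gray [Gra99] treated continuous time. Exponential convergence for noisy monotone automata was studied in [BKM93, MP12].

The four-dimensional rule is due to Ahn [Ahn04], who analysed it for synchronous updates and stochastic faults. Kubica and Preskill [KP19] extended it to other lattices, and Ponarovsky [Pon26] analyses their sweep rule with Toom contours. The Lindbladian version was proposed and simulated in [PCC11]. Drechsler, Oreg and Aharonov [DOA26] proved an exponential lifetime under Pauli noise, for the synchronous rule and for a time-periodic Lindbladian. They record the time-independent case as open; it is contained in Theorem 4(1).

Other local memories are constructed in [DST26], where the proof is in discrete time, and in [SBL26], where the classical control is noiseless. See also [CL26] on memories without synchronisation. Bistability of quantum versions of Toom's rule was found by approximate methods in [KW21, BB25]. We know of no earlier proof of (1.3) or (1.4) for the four-dimensional code, even for Pauli noise, or for Toom's rule with coherent perturbations.

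Stability is better understood in two other situations. Rapidly mixing Lindbladians with a unique steady state are treated in [CLMP15]. In thermal equilibrium, the memory theorem of [AHHH10] has recently been extended to perturbed Hamiltonians [LMF26, YLKR26, MM26]. Those proofs use a stationary Gibbs state, which is not available here.

Our proof uses several known ideas:

- We use Toom contours, and their zero sum property, in the form given by Swart, Szabó and Toninelli [SST22].
- Lemma 9(1) is a variant of the chains of contours of Hartarsky and F. Toninelli [HT24].
- Bounding the norm of a sum over fault paths, and combining such bounds hierarchically by inclusion–exclusion, goes back to [TB05, AGP06]. The difficulty of doing this for topological codes is discussed in [CN22]. Recent thresholds for coherent noise in other settings appear in [TK26, FT26].
- Covering connected sets by cubes of many sizes is standard for greedy lattice animals [CGGK93], and the recursion (3.3) is that of parking on a tree [GP19].

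The new ingredients are Theorem 10, which keeps a full exponential rate for complex weights, and the exact cancellation in Proposition 14.

We do not classify all steady states. Already $\mathcal L^0$ has others, such as a straight line of violated checks, and our results do not concern them. We also leave open perturbations whose terms decay only exponentially in the diameter of their support. Our value of $\varepsilon$ is far below the numerical threshold of [PCC11].

## 2 Dense sets

### 2.1 Toom contours

We need the following result.

**Theorem 6 (Toom contours, [SST22, Section 2.3]).** *Let $V$ be a finite set, let $V_0\subset V$, and let $\pi_0,\dots,\pi_d:V\setminus V_0\to V$ be maps such that the directed graph with edges $(y,\pi_i(y))$ is acyclic. For each $z\in V$ there exist $n\ge1$, distinct points $b_1,\dots,b_n\in V_0$, and directed paths $p_{k,i}$ $(1\le k\le n,\ 0\le i\le d)$, possibly of length zero, such that:*

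1. *for each $k$, the paths $p_{k,0},\dots,p_{k,d}$ start at a common point, which is $z$ if $k=1$;*
2. *for each $i$, the paths $p_{1,i},\dots,p_{n,i}$ end at $b_1,\dots,b_n$ in some order;*
3. *every step of $p_{k,i}$, except possibly the first, has the form $(y,\pi_i(y))$;*
4. *the union of the paths is connected.*

This is the theorem on the presence of a Toom contour, applied to the dependence graph with defective sites $V_0$ and with the pairs $(y,\pi_i(y))$ as edges of type $i$. Its only trajectory is identically zero. The paths are the routes of the charges from the sources to the sinks.

Put $D:=d+1$. We write points of $\mathbb Z^D$ as $(u,n)$ and call $n$ the time. Two points are adjacent if their distance is one. The *box* of a set is the smallest product of intervals containing it.

**Definition 7 (Dense sets).** Let $B\subset\mathbb Z^D$ and $K\ge1$. A finite nonempty connected set $\Gamma$ is *$K$-dense* for $B$ if $|\Gamma|\le K|\Gamma\cap B|$. We write $[B]_K$ for the union of all such sets.

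Note that $B\subset[B]_K$. We fix $r:=10^5$ and set
$$\Delta:=\{-r,\dots,0\}^d,\qquad\Delta_0:=\Delta\setminus\{0\},\qquad\Delta_i:=\{j\in\Delta:j_i=0\}\quad(1\le i\le d).$$

**Proposition 8 (Erosion gives dense sets).** *There is a constant $K_1=K_1(d,r)$ with the following property. Let $A\subset\mathbb Z^d\times\{0,1,\dots\}$ and $B\subset\mathbb Z^D$. Assume that whenever $(u,n)\in A$ has distance more than $r+1$ from $B$, the set $A$ meets $(u+\Delta_i)\times\{n-1\}$ for every $0\le i\le d$. Then $A\subset[B]_{K_1}$. The same holds with each $\Delta_i$ replaced by $-\Delta_i$.*

**Lemma 9 (Joining dense sets).**

1. *Two points that are joined by a path in $[B]_K$ lie in a common $5K$-dense set.*
2. *The box of a finite connected subset of $[B]_K$ is contained in $[B]_{10K}$.*

### 2.2 A Peierls bound for complex weights

Let $m$ and $M$ be powers of two with $m\le M/16$, let $N\ge1$, and fix a point $z_0$ of
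$$I:=(\mathbb Z/M\mathbb Z)^d\times\{0,\dots,N-1\}.$$
We identify subsets of $I$ with their periodic lifts to $\mathbb Z^D$. We call $B\subset I$ *sparse* if every set that is $K$-dense for $B\cup\{z_0\}$ has fewer than $M/16$ points, and has fewer than $m$ points if it contains a lift of $z_0$.

**Theorem 10 (Peierls bound for complex weights).** *For each $K$ there exist $\delta,c>0$ and $C,m_0<\infty$, depending only on $K$ and $d$, such that the following holds if $m\ge m_0$. Let $\nu$ be a complex function on the subsets of $I$ that vanishes on sparse sets and satisfies*
$$\Big|\sum_{B\supset S}\nu(B)\Big|\le\delta^{|S|}\qquad(S\subset I).\tag{2.1}$$
*Then*
$$\Big|\sum_B\nu(B)\Big|\le C\big(e^{-cm}+Ne^{-cM}\big).$$

For $\nu\ge0$, this follows from a union bound over connected sets. For complex $\nu$ there is no union bound, and $\sum_B|\nu(B)|$ may be exponentially large in $|I|$.

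# Part II. Proofs

## 3 Proofs of the combinatorial results

### 3.1 Construction of dense sets

**Proof of Proposition 8.** For each $y=(u,n)\in A$ at distance more than $r+1$ from $B$, choose $\pi_i(y)\in A\cap((u+\Delta_i)\times\{n-1\})$. Fix $z\in A$. Let $V$ be the finite set of points that can be reached from $z$ by these maps, and let $V_0$ consist of the points of $V$ within distance $r+1$ of $B$. Apply Theorem 6.

Each step lowers the time by one. By properties 1 and 2, the total number $n_{\rm e}$ of steps of $p_{1,i},\dots,p_{n,i}$ therefore does not depend on $i$.

Define $H_i(u):=u_i$ for $1\le i\le d$, and $H_0:=-(H_1+\dots+H_d)$. Add the increments of $H_i$ along $p_{k,i}$, over all $k$ and $i$. By properties 1 and 2, and since $\sum_iH_i=0$, the result is zero.

The function $H_0$ does not decrease on any step, and it increases by at least one on all but $n$ of the steps of the paths $p_{k,0}$. For $i\ge1$, the function $H_i$ is constant along $p_{k,i}$ after the first step, and on that step it decreases by at most $r$. Hence $n_{\rm e}-n-drn\le0$.

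Replace each step by a path of at most $r$ unit steps, and join each $b_k$ to $B$ by at most $r+1$ unit steps. We obtain a connected set $\Gamma\ni z$ with
$$|\Gamma|\le\big((d+1)r(1+dr)+r+2\big)n,\qquad|\Gamma\cap B|\ge(2r+3)^{-D}n.$$
This proves the first claim. The second follows by reflection. ∎

**Proof of Lemma 9.** 1. Let a path in $[B]_K$ join $z$ to $z'$, and choose a $K$-dense set containing each of its points. Go through these sets in order of decreasing size, and keep a set if it is disjoint from those already kept. Every chosen set then meets a kept set that is at least as large.

To each kept set $\Gamma$ attach a ball of radius $2|\Gamma|-1$ centred at a point of $\Gamma$. Each point of the path lies in one of these balls together with all its neighbours. Erasing repetitions, we find distinct kept sets $\Gamma_1,\dots,\Gamma_k$ such that consecutive balls intersect, the first contains $z$, and the last contains $z'$.

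Join $z$, the successive centres, and $z'$ by shortest paths. These have at most $4\sum_j|\Gamma_j|$ points in total. Together with the $\Gamma_j$ they form a connected set of size at most $5\sum_j|\Gamma_j|$. Since the $\Gamma_j$ are disjoint, it contains at least $\sum_j|\Gamma_j|/K$ points of $B$.

2. Let $z,z'$ realise the diameter of the set, and let $\Gamma$ be a $5K$-dense set containing both. Each point $y$ of the box satisfies $|y-z|\le|z-z'|<|\Gamma|$. Adding a shortest path from $z$ to $y$ at most doubles the size of $\Gamma$. ∎

### 3.2 The bound for complex weights

**Proof of Theorem 10.** Every function $g$ on the subsets of $I$ has a unique expansion $g(B)=\sum_S\hat g(S)\,1_{\{S\subset B\}}$. Define
$$\|g\|_\delta:=\sum_S|\hat g(S)|\,\delta^{|S|}.$$
This is a norm, and $\|gg'\|_\delta\le\|g\|_\delta\|g'\|_\delta$ if $g$ and $g'$ depend on disjoint parts of $I$. If $g=1$ on all sets that are not sparse, then (2.1) gives
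$$\Big|\sum_B\nu(B)\Big|=\Big|\sum_B\nu(B)g(B)\Big|\le\|g\|_\delta.\tag{3.1}$$
We will construct such a function with small norm.

*Step 1: a partition.* A connected set with $n$ points can be traversed by a walk with at most $2n$ points. Any $j$ consecutive points of the walk meet at most $2^D$ cubes of a grid of side $j$. So the set meets at most
$$c_D\max(1,n/j),\qquad c_D:=3\cdot2^D,\tag{3.2}$$
cubes of such a grid. Let $m_0$ be a power of two with $m_0>5c_DK$, and put $M':=M/16$.

Translate so that $z_0=0$. A *dyadic cube* of side $2^k$ is a set $2^ky+\{0,\dots,2^k-1\}^D$ with $y\in\mathbb Z^D$. Its *children* are the $2^D$ dyadic cubes of half the side inside it. Call it *central* if it lies in $[-2^k,2^k)^D$ or in a periodic copy of this set.

Start with the dyadic cubes of side $M'$, and keep replacing central cubes of side larger than $m$ by their children. This gives a periodic partition $\mathcal P$ of $\mathbb Z^D$. Up to periodicity, it has at most $4^D$ cubes of each side smaller than $M'$, and at most $16^dN$ cubes of side $M'$ that meet $I$. A cube of $\mathcal P$ of side $2^k>m$ has distance at least $2^k$ from the origin.

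*Step 2: the function $g$.* Define the *load* $w(Q)$ of a dyadic cube by $w(Q):=|Q\cap B|$ if $Q$ has side $m_0$, and by
$$w(Q):=\sum_{Q'\text{ child of }Q}(w(Q')-1)^+\tag{3.3}$$
for larger cubes. Put $a:=4^{-D}/m_0$. Let $g_Q(B)$ be the indicator that $w(Q)\ge a\operatorname{side}(Q)$, and let
$$g:=1-\prod_Q(1-g_Q).$$
The product runs over the cubes of $\mathcal P$ that meet $I$, taken up to periodicity. Its factors depend on disjoint parts of $I$.

*Step 3: if $g(B)=0$, then $B$ is sparse.* Let $\Gamma$ be connected with $n$ points. Assume that $n\ge M'$, or that $0\in\Gamma$ and $n\ge m$. In both cases, every cube of $\mathcal P$ that meets $\Gamma$ has side at most $\min(n,M')$.

A dyadic cube of side $M'$ contains at most $4^D$ cubes of $\mathcal P$ of each side. By (3.2), the sides of the cubes of $\mathcal P$ that meet $\Gamma$ therefore add up to at most
$$c_D\max(1,n/M')\cdot2\cdot4^D\min(n,M')=2\cdot4^Dc_Dn.$$
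Since $g(B)=0$, their loads add up to at most $2c_Dn/m_0$.

Using $w\le(w-1)^++1$, induction on the side of $Q$ gives
$$|\Gamma\cap B\cap Q|\le w(Q)+\#\{Q'\subsetneq Q\text{ dyadic}:\operatorname{side}(Q')\ge m_0,\ Q'\cap\Gamma\ne\emptyset\}.$$
We sum this over the cubes of $\mathcal P$ that meet $\Gamma$. All cubes counted in the last term have side at most $n$. By (3.2), there are at most $2c_Dn/m_0$ of them.

Finally, a cube of side $m_0$ contains at most one lift of $z_0$, so $\Gamma$ contains at most $c_Dn/m_0$ lifts. Altogether,
$$|\Gamma\cap(B\cup\{z_0\})|\le5c_Dn/m_0<n/K.$$
Thus $\Gamma$ is not $K$-dense.

*Step 4: the norm of $g$.* Set $\lambda:=2^{D+3}$ and $\delta:=1/(4\lambda m_0^D)$. For a function $w$ of $B$ with values in $\{0,1,\dots\}$, let
$$\varphi(w):=\sum_{j\ge0}\lambda^j\,\|1_{\{w=j\}}\|_\delta.$$
If $w$ and $w'$ depend on disjoint parts of $I$, then $\varphi(w+w')\le\varphi(w)\varphi(w')$. For $z\in I$ we have $\varphi(1_{\{z\in B\}})=1+\delta+\lambda\delta\le e^{2\lambda\delta}$. So cubes of side $m_0$ satisfy $\varphi(w(Q))\le e^{1/2}\le2$.

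Writing $1_{\{w\le1\}}=1-\sum_{j\ge2}1_{\{w=j\}}$, we get
$$\varphi\big((w-1)^+\big)\le1+\sum_{j\ge2}(1+\lambda^{j-1})\|1_{\{w=j\}}\|_\delta\le1+\frac{2\varphi(w)}{\lambda}.$$
Since $(1+4/\lambda)^{2^D}\le2$, induction in (3.3) shows that $\varphi(w(Q))\le2$ for cubes of every side. Hence $\|g_Q\|_\delta\le2\lambda^{-a\operatorname{side}(Q)}$. By Step 1,
$$x:=\sum_Q\|g_Q\|_\delta\le C\big(e^{-cm}+Ne^{-cM}\big).$$
Expanding the product that defines $g$ gives $\|g\|_\delta\le e^x-1$. By (3.1), and by (2.1) with $S=\emptyset$, we conclude that $|\sum_B\nu(B)|\le\min(1,e^x-1)\le2x$. ∎

## 4 Fault paths

Throughout this section we are in the setting of Theorem 2, normalised so that $\|O\|=\|\mathcal W\|_\diamond=1$. A *Pauli operator* is a tensor product of Pauli matrices multiplied by a phase. We use one standard property of the codes.

**Lemma 11 (Local operators).** *A Pauli operator that commutes with all checks, and is supported in a box of side at most $L/2$, acts on the range of $\Pi$ as a phase.*

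**Proof.** The faces carrying its $X$-part form a cycle modulo two inside a contractible box. For $d=4$, this cycle is the boundary of a set of cubes in the box, so the $X$-part is a product of checks. The same argument on the dual lattice applies to the $Z$-part. For $d=2$, the cycle is empty, and each $Z_f$ is constant on the range of $\Pi$. ∎

### 4.1 Cells and clocks

Let $\ell\ge10(R+2)$ be an integer, to be chosen in Section 5, and put $\tau:=70\ell$. Let $M$ be the power of two with $\ell\le L/M<2\ell$. We assume that $L$ is large in terms of $\ell$ and $r$.

*Block* $u\in(\mathbb Z/M\mathbb Z)^d$ consists of the vertices $v$ with $\lfloor Mv_i/L\rfloor=u_i$ for all $i$. Its sides contain between $\ell$ and $2\ell$ vertices. *Step* $n$ is the time interval $[n\tau,(n+1)\tau)$. The *cell* $(u,n)$ is the product of block $u$ and step $n$.

We put $N:=\lfloor T/\tau\rfloor+1$ and view the set $I$ of Subsection 2.2 as a set of cells. We let $z_0$ be the cell containing $(v_0,s)$.

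Geometric arguments will be written for the $Z$-checks. For $d=4$ they are repeated on the dual lattice. The dual vertex $v+(\frac12,\dots,\frac12)$ is placed in the block of $v$, and signs are reversed if the dual orientation is reversed.

Give each move an independent Poisson clock of rate one on $\mathbb R$, and let $\xi$ be the collection of all rings. Almost surely the rings occur at distinct times, different from $s$, $T$ and the multiples of $\tau$. For $\theta\in\mathbb C^I$, let $\Lambda^{\xi,\theta}$ be the following evolution. At each ring it applies the corresponding move. Between rings it has generator $\sum_v\theta_{z(v,t)}\mathcal V_{v,t}$, where $z(v,t)$ is the cell containing $(v,t)$. Define
$$h(\xi,\theta):=\operatorname{tr}\big[O\,\Lambda^{\xi,\theta}_{T,s}\,\mathcal W\,\Lambda^{\xi,\theta}_{s,0}(\rho)\big].\tag{4.1}$$
This function is entire in $\theta$, and bounded on bounded sets uniformly in $\xi$. Expanding $\Lambda$ in a Dyson series in the moves gives
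$$\operatorname{tr}[O\,\Lambda_{T,s}\mathcal W\Lambda_{s,0}(\rho)]=\mathbb E\,h(\xi,1_I).\tag{4.2}$$

We call a cell $(u,n)$ *good* if the following two conditions hold, on both lattices if $d=4$.

**(G1)** There is no sequence of vertices $w_0,\dots,w_{r\ell-1}$, with times $t_0>\dots>t_{r\ell-1}$ in steps $n-1$ and $n$, such that $w_0$ is within distance one of block $u$, each $w_j-w_{j+1}$ is one of $\mathbf e_1,\dots,\mathbf e_d$, and a move with upper corner $w_j$ rings at time $t_j$.

**(G2)** Put $t^*(v):=(n-1)\tau$ outside block $u$. Inside the block, let $t^*(v)$ be the first time by which every move with lower corner $v$ has rung after time $\max_it^*(v-\mathbf e_i)$. Then $t^*(v)\le n\tau$ throughout the block.

Let $\mathrm{Bad}(\xi)$ be the set of cells in $I$ that are not good.

**Lemma 12 (Bad cells are rare).** *There are constants $p_\ell$, tending to zero as $\ell\to\infty$, such that $\mathbb P[S\subset\mathrm{Bad}(\xi)]\le p_\ell^{|S|}$ for all $S\subset I$.*

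**Proof.** Put $k:=r\ell$. Since $d\binom d2\le24$, the expected number of sequences in (G1) is at most
$$(2\ell+2)^d\,\frac{(48\tau)^k}{k!}\le(2\ell+2)^d\,10^{-k}.$$

In (G2), the waiting times $t^*(v)-\max_it^*(v-\mathbf e_i)$ are independent, by the lack of memory of the clocks. Each is a maximum $\eta$ of $\binom d2$ standard exponential variables, so $\mathbb Ee^{\eta/2}\le d^2$. The largest value of $t^*-(n-1)\tau$ is the largest sum of waiting times along an increasing path from the bottom to the top corner of the block. There are at most $d^{2d\ell}$ such paths, each with at most $2d\ell$ vertices. So (G2) fails with probability at most $d^{6d\ell}e^{-\tau/2}\le e^{-\ell}$.

Whether a cell is good depends only on the clocks in cells within distance $r+1$. Every set $S$ contains at least $|S|/(4r+5)^D$ cells at mutual distances greater than $2r+2$, and these are good or bad independently. ∎

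### 4.2 Runs and their syndromes

Fix $\xi$. A *fault* at $(v,t)$ is a Pauli operator on the faces in $v+[-R,R]^d$, applied at time $t\in[0,T]$.

A finite list of faults defines a *run* on $[0,T]$, as follows. Start with $E=1$. At each fault, multiply $E$ on the left by that fault. At a ring, say that the move *fires* if $E$ anticommutes with both of its checks. In that case, multiply $E$ on the left by $X_f$, or by $Z_f$ for a dual move. The final value of $E$ is the *output*.

The *syndrome* at a given time is the set of edges whose checks anticommute with the current value of $E$. We take it to be right continuous, and empty at negative times. It is a boundary, so it has even degree at each vertex. A vertex is *touched* if this degree is nonzero. A cell $(u,n)\in I$ is *active* if some vertex of block $u$ is touched at some time $t\le T$ in step $n$.

**Lemma 13 (Runs stay in dense sets).** *Assume that $B\subset I$ contains $\mathrm{Bad}(\xi)$ and the cells of all faults of a run. Then all active cells of the run belong to $[B]_{K_1}$.*

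**Proof.** We verify the hypothesis of Proposition 8. Let $(u,n)$ have distance more than $r+1$ from $B$, and let a vertex of block $u$ be touched at a time $t$ in step $n$. Put $t_-:=(n-1)\tau$. The cell is good, and during $[t_-,t]$ no fault changes the syndrome at any vertex of the blocks $u+\Delta$.

When the move $(v;j,k)$ fires, the vertices $v$, $v+\mathbf e_j$ and $v+\mathbf e_k$ are already touched. So only its upper corner $w$ can become newly touched, and both $w-\mathbf e_j$ and $w-\mathbf e_k$ were touched just before.

This lets us trace a touched vertex backwards. Start from a vertex $w_0$ in block $u$, or one unit step below it, that is touched at some time in $[t_-,t]$. If $w_0$ is touched at time $t_-$, stop. Otherwise, consider the move at which it first becomes touched after $t_-$. Pass to one of the two vertices just described, and repeat. By (G1), the procedure stops after fewer than $r\ell$ steps. It therefore stays in the blocks $u+\Delta$ and ends at a vertex touched at time $t_-$.

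Let $1\le i\le d$. At each step we may choose a direction other than $i$. Starting from the given vertex of block $u$, we find an active cell in $(u+\Delta_i)\times\{n-1\}$.

For $i=0$, it suffices to find a vertex outside block $u$, one unit step below it, that is touched during $[t_-,t]$. Tracing it backwards then ends in a block of $u+\Delta_0$. Suppose there is none. We claim that each vertex $v$ of the block is untouched during $[t^*(v),t]$.

By induction, all $v-\mathbf e_j$ are untouched from time $t':=\max_jt^*(v-\mathbf e_j)$ until time $t$. In this period the syndrome contains no edge $\{v-\mathbf e_j,v\}$, and no move with lower corner $v-\mathbf e_j$ fires. So syndrome edges at $v$ can only disappear. If two of them were present at time $t^*(v)$, the corresponding move would have removed them when it rang in $(t',t^*(v)]$. Since the degree is even, $v$ is untouched at time $t^*(v)$ and stays so. This proves the claim.

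By (G2), $t^*(v)\le n\tau\le t$ throughout the block. Hence no vertex of the block is touched at time $t$, a contradiction. ∎

### 4.3 Sparse faults contribute nothing

From now on, sparseness refers to $K:=50K_1$. Let $\hat Y$ be the set of cells $(u,N-1)$ such that block $u$ contains a vertex of a face in $Y$.

**Proposition 14 (Exact cancellation).** *Assume that $m\le\operatorname{dist}(z_0,\hat Y)$. If $F\cup\mathrm{Bad}(\xi)$ is sparse, then $h(\xi,1_F)=0$.*

The idea is that the faults near $z_0$ can be summed separately, and their sum vanishes because $\mathcal W$ annihilates the trace. It is not enough that two clusters of activity are disjoint. The history of an $X$-error loop can link with that of a $Z$-error loop, which produces a sign. We avoid this by separating the boxes of the clusters.

**Proof of Proposition 14.** *Step 1: expansion.* Write $\mathcal W$ and each $\mathcal V_{v,t}$ as a linear combination of maps $\sigma\mapsto P\sigma P'^\dagger$, where $P,P'$ are tensor products of Pauli matrices. Insert this in the Dyson series for (4.1).

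A term is indexed by a *fault path* $\gamma$, which is a finite set of quadruples $(v,t,P,P')$. One quadruple sits at $(v_0,s)$ and comes from $\mathcal W$. The others lie in the cells of $F$. The operators $P$ define a run with output $E$, and the operators $P'$ define a run with output $E'$.

If $G,G'$ are Pauli operators, the move (1.1) sends $G\rho G'^\dagger$ to $X_fG\rho G'^\dagger X_f$ when it fires for both. It leaves $G\rho G'^\dagger$ unchanged when it fires for neither, and gives zero otherwise. Dual moves behave in the same way. Therefore
$$h(\xi,1_F)=\int\mu(d\gamma)\,\chi(\gamma)\operatorname{tr}[OE\rho E'^\dagger],\tag{4.3}$$
where $\chi(\gamma)$ is the indicator that the same rings fire in both runs. The finite complex measure $\mu$ has as its density the product of the coefficients of the quadruples. In particular, it factorises over disjoint sets of cells.

*Step 2: geometry.* Put $B:=F\cup\mathrm{Bad}(\xi)\cup\{z_0\}$. By a *cluster* we mean a connected component of $[B]_{K_1}\cap I$. By sparseness and Lemma 9(1), each cluster lifts to sets of diameter less than $M/16$. By Lemma 9(2), its box lies in $[B]_{10K_1}\cap I$.

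Let $\mathcal U$ be the component of $z_0$ in $[B]_{10K_1}\cap I$. Applying Lemma 9(1) again, we see that all points of $\mathcal U$ are within distance $m-2$ of $z_0$. So $\operatorname{dist}(\mathcal U,\hat Y)\ge2$.

Call a cluster *inner* if it lies in $\mathcal U$, and *outer* otherwise. Call it *live* if it meets step $N-1$, and *dead* otherwise. Say that two clusters are *spatially separated* if the spatial projections of their boxes have distance at least two. The box of an inner cluster and the box of an outer cluster lie in different components of $[B]_{10K_1}\cap I$. Consequently:

**(a)** An inner and an outer cluster are spatially separated, or one is entirely earlier than the other.

**(b)** A live inner cluster is spatially separated from every live outer cluster. Its spatial projection has distance at least two from that of $\hat Y$.

For the last statement, note that the box of a live inner cluster lies in $\mathcal U$ and contains the whole spatial projection of the cluster at step $N-1$.

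*Step 3: runs split over clusters.* Consider either of the two runs of $\gamma$. For a cluster $U$, consider the run that keeps only the faults in $U$, and let $E_U$ be its output.

By Lemma 13, its active cells lie in $[B]_{K_1}$. A cell can become active only if it equals or is adjacent to the cell of a fault, or is adjacent to a cell that became active earlier. So all its active cells lie in $U$. Every factor of $E_U$ is thus applied in a step that meets $U$, and is supported within distance $R+2$ of the blocks of $U$.

At each time, the runs of different clusters touch disjoint sets of vertices. A move reads two edges at a single vertex. By induction over the rings and faults, the full run is the superposition of the runs of the clusters. The same is true for the run of any collection of clusters.

Split $\gamma$ into the parts $\gamma_1$ and $\gamma_2$ lying in inner and outer clusters. Let $E_1,E'_1$ and $E_2,E'_2$ be their outputs. The rings that fire for $\gamma_1$ and for $\gamma_2$ lie in disjoint sets of cells, so
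$$\chi(\gamma)=\chi(\gamma_1)\chi(\gamma_2).\tag{4.4}$$

*Step 4: signs.* The run of a dead cluster $U$ ends with empty syndromes. By Lemma 11, $E_U$ acts on the range of $\Pi$ as a phase. In particular, the outputs of two dead clusters cannot anticommute, so they commute.

Let $S_1$ and $S_2$ be the products of the $E_U$ over the dead inner and the dead outer clusters, with phases adjusted so that $S_1\Pi=S_2\Pi=\Pi$. Write $E_1=A_1S_1$ and $E_2=A_2S_2$. Up to phases, $A_1$ and $A_2$ are the products of the $E_U$ over the live inner and the live outer clusters.

Let $\langle G,G'\rangle\in\{\pm1\}$ be the commutation sign of two Pauli operators. It is multiplicative in each argument. To rearrange the time-ordered product $E$ into $E_1E_2$, we must exchange each inner factor with every later outer factor.

Fix an inner cluster $U$ and an outer cluster $U'$, and use (a). If they are spatially separated, their factors commute, since $\ell\ge10(R+2)$. If $U'$ is entirely earlier, no exchange is needed. If $U$ is entirely earlier, then $U$ is dead and the exchanges give the sign $\langle E_U,E_{U'}\rangle$. This sign is $1$ unless $U'$ is live.

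A live cluster is never entirely earlier than another cluster. So each pair with $U$ dead and $U'$ live contributes $\langle E_U,E_{U'}\rangle$, and all other pairs contribute $1$. The total sign is $\langle S_1,A_2\rangle$, which gives
$$E=\langle S_1,A_2\rangle\,A_1S_1A_2S_2=A_1A_2S_1S_2.$$
It follows that
$$E\Pi=A_1A_2\Pi,\qquad E_1\Pi=A_1\Pi,\qquad E_2\Pi=A_2\Pi.\tag{4.5}$$
The same holds for the primed run.

*Step 5: factorisation.* Put $G_1:=A_1'^\dagger A_1$ and $G_2:=A_2'^\dagger OA_2$. By (b), the supports of $A_1,A_1'$ are disjoint from those of $O,A_2,A_2'$, and no check meets supports from both groups. So (4.5) gives $\operatorname{tr}[OE\rho E'^\dagger]=\operatorname{tr}[G_2G_1\rho]$.

If some check anticommutes with $G_1$, then it commutes with $G_2$ and fixes $\rho$. In this case $\operatorname{tr}[G_2G_1\rho]$ and $\operatorname{tr}[G_1\rho]$ both vanish. Otherwise $G_1\rho$ is a multiple of $\rho$ by Lemma 11, which applies because $\mathcal U$ has diameter less than $M/8$. In both cases $\operatorname{tr}[G_2G_1\rho]=\operatorname{tr}[G_1\rho]\operatorname{tr}[G_2\rho]$, that is,
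$$\operatorname{tr}[OE\rho E'^\dagger]=\operatorname{tr}[E_1\rho E_1'^\dagger]\;\operatorname{tr}[OE_2\rho E_2'^\dagger].\tag{4.6}$$

By (4.4) and (4.6), the integral (4.3) is the product of an integral over $\gamma_1$ and an integral over $\gamma_2$. The quadruple that comes from $\mathcal W$ belongs to $\gamma_1$. Reading Step 1 backwards, we see that the first integral equals
$$\operatorname{tr}\big[\Lambda^{\xi,\theta}_{T,s}\,\mathcal W\,\Lambda^{\xi,\theta}_{s,0}(\rho)\big]\qquad\text{with }\theta=1_{F\cap\mathcal U}.$$
This is zero, because $\Lambda^{\xi,\theta}$ preserves the trace and $\mathcal W$ annihilates it. ∎

## 5 The Peierls argument

### 5.1 Bounds on the weights

For $F\subset I$, let $\hat h(\xi,F)$ be the sum of the Taylor coefficients of $h(\xi,\cdot)$ over the monomials that involve exactly the variables $\theta_z$ with $z\in F$. Then
$$h(\xi,1_F)=\sum_{F'\subset F}\hat h(\xi,F').\tag{5.1}$$
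Define
$$\nu(B):=\mathbb E\sum_{F\subset I}\hat h(\xi,F)\,1_{\{F\cup\mathrm{Bad}(\xi)=B\}}\qquad(B\subset I).\tag{5.2}$$

**Lemma 15 (Small weights).** *For each $\delta>0$, one can choose first $\ell$ and then $\varepsilon$, depending only on $\delta$, $d$ and $R$, so that $\nu$ satisfies (2.1).*

**Proof.** Decomposing according to the set $S'$ of good cells in $S$ gives
$$\sum_{B\supset S}\nu(B)=\sum_{S'\subset S}\mathbb E\Big[1_{\{S\cap\mathrm{Bad}(\xi)=S\setminus S'\}}\sum_{F\supset S'}\hat h(\xi,F)\Big].\tag{5.3}$$
Let $J\subset\mathbb T\times\mathbb R$ be the union of the cells within distance $r+1$ of $S$. Assign the moves in $\mathcal L^0_v$ to the vertex $v$, and let $\xi_J$ be the rings in $J$. They determine the indicator in (5.3).

Set $\theta_z=1$ for $z\notin S'$, and consider
$$H\big((\theta_z)_{z\in S'}\big):=\mathbb E[h(\xi,\theta)\mid\xi_J].$$
Averaging over the clocks outside $J$ restores the terms $\mathcal L^0_v$ there. So $H$ has the form (4.1), for an evolution that applies the moves of $\xi_J$ and between them has generator
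$$\sum_{v:\,(v,t)\notin J}\mathcal L_{v,t}+\sum_{v:\,(v,t)\in J}\theta_{z(v,t)}\mathcal V_{v,t}.$$
The first sum is a Lindbladian, and the moves are channels. Both therefore give contractions in the trace norm. A cell has volume at most $\Omega:=(2\ell)^d\tau$, so expanding in the second sum yields
$$|H|\le\exp\Big(\varepsilon\Omega\Big[(2r+3)^D|S|+\sum_{z\in S'}|\theta_z|\Big]\Big).$$

Let $\varrho:=1/(\varepsilon\Omega)$, and assume that $\varrho\ge(2r+3)^D$. Then $|H|\le e^{2|S|}$ when all $|\theta_z|\le\varrho$.

The conditional expectation of $\sum_{F\supset S'}\hat h(\xi,F)$ is the sum of those Taylor coefficients of $H$ for which every exponent is positive. By Cauchy's estimate, its modulus is at most $e^{2|S|}(\varrho-1)^{-|S'|}$. Inserting this and Lemma 12 in (5.3), we obtain
$$\Big|\sum_{B\supset S}\nu(B)\Big|\le\Big(e^2\Big(p_\ell+\frac1{\varrho-1}\Big)\Big)^{|S|}.$$
Choose $\ell$ so that $e^2p_\ell\le\delta/2$. Then choose $\varepsilon$ so small that also $e^2/(\varrho-1)\le\delta/2$. ∎

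### 5.2 Decay of the response

**Proof of Theorem 2.** Take $\delta$ and $m_0$ from Theorem 10 with $K=50K_1$. They do not depend on $\ell$. Choose $\ell$ and $\varepsilon$ by Lemma 15. Choose $L_0$ large in terms of $\ell$ and $r$, and such that $M\ge16m_0$.

By the definition of the cells,
$$\operatorname{dist}(z_0,\hat Y)\ge\max\Big(\frac{T-s}{\tau},\frac{\operatorname{dist}(v_0,Y)}{2\ell}\Big)-1.\tag{5.4}$$
The left-hand side of (1.3) is at most one. So (1.3) holds for large $C$ if $\operatorname{dist}(z_0,\hat Y)<m_0$. Otherwise, let $m$ be the largest power of two not exceeding $\min(\operatorname{dist}(z_0,\hat Y),M/16)$. Then $m\ge m_0$.

Subsets of sparse sets are sparse. If $F\cup\mathrm{Bad}(\xi)$ is sparse, Proposition 14 therefore gives $h(\xi,1_{F'})=0$ for all $F'\subset F$. By (5.1), this implies $\hat h(\xi,F)=0$. Thus $\nu$ vanishes on sparse sets.

By (4.2), (5.1) and (5.2), the response equals $\sum_B\nu(B)$. Theorem 10 bounds its modulus by $C(e^{-cm}+Ne^{-cM})$. Now (1.3) follows from (5.4), $M>L/(2\ell)$ and $N\le1+T$. ∎

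**Remark 16 (Discrete time).** The proof also applies to circuits in which layers of moves with disjoint supports alternate with layers of channels $\mathrm{id}+\mathcal V_{v,t}$ with $\|\mathcal V_{v,t}\|_\diamond\le\varepsilon$. Assume that each move occurs in any $q$ consecutive layers of moves, and let the constants depend on $q$. The rings are now deterministic, and each backward step in Lemma 13 passes to an earlier layer. With $\tau=2dq\ell$ and $r>4dq$, no cell is bad. The Dyson series becomes a finite sum, and in Lemma 15 one uses $\|\mathrm{id}+\theta\mathcal V_{v,t}\|_\diamond\le e^{\varepsilon|\theta|}$.

### 5.3 Stability of the phase

For two admissible protocols, Duhamel's formula gives
$$\Lambda_{T,0}-\Lambda'_{T,0}=\int_0^T\sum_v\Lambda_{T,s}\,(\mathcal L_{v,s}-\mathcal L'_{v,s})\,\Lambda'_{s,0}\,ds.$$
The protocol that follows $\mathcal L'$ until time $s$ and $\mathcal L$ afterwards is admissible, and $\mathcal L_{v,s}-\mathcal L'_{v,s}$ annihilates the trace. So Theorem 2 implies
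$$\big|\operatorname{tr}[O(\Lambda_{T,0}-\Lambda'_{T,0})(\rho)]\big|\le C\|O\|\int_0^T\!\sum_v\|\mathcal L_{v,s}-\mathcal L'_{v,s}\|_\diamond\Big(e^{-c(T-s+\operatorname{dist}(v,Y))}+(1+T)e^{-cL}\Big)ds.\tag{5.5}$$

**Proof of Theorem 3.** We use a standard consequence of the Lieb–Robinson bound for bounded finite-range Lindbladians [NVZ11]. For fixed time, the finite-volume evolutions of a local observable converge in norm, to a limit that does not depend on the boundary conditions. The limits define contractions of the quasi-local algebra.

We may therefore let $L\to\infty$ in (5.5). For piecewise constant, translation invariant protocols, summing over $v$ gives
$$\big|\omega_0(\Lambda_{T,0}^*O)-\omega_0(\Lambda'^*_{T,0}O)\big|\le C|Y|\,\|O\|\int_0^T\|\mathcal L_s-\mathcal L'_s\|\,e^{-c(T-s)}ds.\tag{5.6}$$

Compare running $\mathcal L$ for time $t'+t$ with running $\mathcal L^0$ for time $t'$ and then $\mathcal L$ for time $t$. Since $\omega_0$ is stationary for $\mathcal L^0$, (5.6) shows that $\omega_0(e^{t\mathcal L^*}O)$ converges as $t\to\infty$. The convergence extends to quasi-local observables by density. The semigroup property then shows that the limit is stationary.

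Next, compare running $\mathcal L$ for time $t'+t$ with running $\mathcal L'$ for time $t'$ and then $\mathcal L$ for time $t$. Letting $t'\to\infty$ in (5.6) gives (1.4). ∎

**Proof of Theorem 4.** Put $T:=t+L$, and consider two admissible protocols that agree during the last $t'$ units of $[0,T]$. The diamond norm of a difference of channels is attained on states with a reference system. Taking for $Y$ the set of all faces in (5.5), we get
$$\|(\Lambda_{T,0}-\Lambda'_{T,0})\mathcal E\|_\diamond\le CL^4e^{-ct'}+CL^4(1+T)^2e^{-cL}.$$
The left-hand side is at most $2$, and $\min(2,x+y)\le x+\sqrt{2y}$ for $x,y\ge0$. After changing the constants, the bound becomes $CL^4e^{-ct'}+C(1+t)e^{-cL}$. We apply it to three pairs of protocols.

1. Compare the given protocol for time $t$ followed by $\mathcal L^0$ with the constant protocol $\mathcal L^0$. Here $t'=L$.
2. Compare the constant protocol $\mathcal L$ with $\mathcal L^0$ for time $t$ followed by $\mathcal L$. Here $t'=L$.
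3. Compare $\mathcal L'$ for time $L$ followed by $\mathcal L$ with $\mathcal L^0$ for time $t$ followed by $\mathcal L$. Here $t'=\min(t,L)$.

Since $\mathcal L^0\mathcal E=0$, these give the three claims, after absorbing $L^4e^{-cL}$ into the second term by decreasing $c$. ∎

### 5.4 The upper bound on the lifetime

**Proof of Proposition 5.** Consider the plane of faces $(v;1,2)$ with $v_3=v_4=0$. Its *cross* consists of the $2L-1$ faces with $v_1=0$ or $v_2=0$. Divide time into periods of length $2L^2+1$. During the first unit of each period, add the term $\frac\varepsilon2(X_f\,\cdot\,X_f-\mathrm{id})$ for each face $f$ of the cross. This protocol is admissible.

An encoded state $\rho$ evolves into a mixture of states $X^x\rho X^x$, where $x$ is a configuration of bits on the plane and $X^x:=\prod_fX_f^{x_f}$. Indeed, no dual move and no move outside the plane can fire. At rate one, each bit takes the majority value of itself and its two lower neighbours. While the perturbation is on, each bit of the cross is also replaced by a fair bit at rate $\varepsilon$.

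Couple the chains started from $x\equiv0$ and $x\equiv1$ by using the same clocks and fair bits. With probability $(\frac\varepsilon2e^{-1-\varepsilon})^{2L-1}$, during the first unit of a given period each bit of the cross is replaced exactly once, by $1$, and makes no majority update.

On this event the cross stays equal to $1$ for the rest of the period, because each of its faces has a lower neighbour in the cross. Any other bit becomes $1$, and stays so, at its first update after both lower neighbours have done so. The expected time to fill the plane is at most $L^2$. So with conditional probability at least $\frac12$, the two chains meet within the period.

The chains therefore meet by time $e^{C'L}$ with probability at least $\frac12$, for a suitable $C'$. The product $\bar X$ of the $X_f$ over the plane is a nontrivial logical operator, so there is a code vector $\psi$ orthogonal to $\bar X\psi$. The two chains describe the evolutions of $\psi$ and $\bar X\psi$, and the claim follows. ∎
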